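# CHEEGER CONSTANTS OF DOMAINS AND THE SIZE OF SURGERY DIAGRAMS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A hyperbolic 3-manifold $M$ can be described by a *rational surgery diagram*. This is a link diagram in which some components carry filling slopes in $\mathbb Q\cup\{\infty\}$ and the rest are left unfilled. Let $\mathrm{cr}(M)$ be the least number of crossings in such a diagram. This paper concerns the extent to which $\mathrm{cr}(M)$ can be read off from the geometry of $M$. Our hyperbolic manifolds are compact, connected and orientable, and geometric statements refer to the complete finite-volume metric on the interior. The letter $C$ denotes a universal positive constant, which may change from line to line.

Costantino and D. Thurston [3] proved that $\mathrm{cr}(M)\le C\,\mathrm{Vol}(M)^2$, and observed that $\mathrm{Vol}(M)\le C\,\mathrm{cr}(M)$. Lackenby [14] found a lower bound involving the Cheeger constant $h(M)$. Two crossings of a diagram $D$ lie in the same *twist region* if they are joined by a sequence of bigons, and the *twist number* $t(D)$ counts the twist regions.

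**Theorem 1.1.** (Lackenby [14]) *Every rational surgery diagram $D$ of a hyperbolic 3-manifold $M$ satisfies*
$$h(M)\,\mathrm{Vol}(M)\le 4\pi(24\sqrt2+16\sqrt3)\sqrt{t(D)}.$$

This shows that the quadratic upper bound is attained by expanding families, where $h(M)$ is bounded away from zero. For other manifolds it may say very little. If $M$ consists of two large expanding halves that meet along a surface of bounded area, then the left-hand side is bounded.

We will strengthen Theorem 1.1 to an inequality that is sharp, up to a logarithm, for *every* hyperbolic 3-manifold. A *domain* is a non-empty connected open subset $U$ of the interior of $M$. Its Cheeger constant is
$$h(U)=\inf_S\frac{\mathrm{Area}(S)}{\min\{\mathrm{Vol}(U'),\mathrm{Vol}(U'')\}},$$
where $S$ ranges over surfaces in $U$ that divide it into two parts $U'$ and $U''$. The frontier of $U$ does not count towards the area. Put
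$$H(U)=h(U)\,\mathrm{Vol}(U),$$
and write $a_+=\max\{a,0\}$. The following is our main inequality.

**Theorem 1.2.** *Let $D$ be a rational surgery diagram of a hyperbolic 3-manifold $M$, and let $U_1,\dots,U_k$ be disjoint domains in $M$. Then*
$$\sum_{i=1}^k\big(H(U_i)-80\pi\big)_+^2\le 216\,\pi^2\,t(D).$$

Taking the single domain $M$ gives
$$h(M)\,\mathrm{Vol}(M)\le 6\sqrt6\,\pi\sqrt{t(D)}+80\pi .$$
This is stronger than Theorem 1.1 for every diagram, and it lowers the coefficient of $\sqrt{t(D)}$ from about $775$ to less than $47$. We do not claim that this coefficient is optimal. The more important gain is that Theorem 1.2 has a converse. Define
$$\beta(M)=\sup\sum_i H(U_i)^2,$$
the supremum being over all finite collections of disjoint domains.

**Theorem 1.3.** *For every hyperbolic 3-manifold $M$,*
$$C^{-1}\beta(M)\le \mathrm{cr}(M)\le C\,\beta(M)\log\big(2+\mathrm{Vol}(M)\big).$$
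*The lower bound also holds for the twist number of any rational surgery diagram of $M$.*

By [3], expanding families attain the lower bound up to a constant. It is natural to hope that $\mathrm{cr}(M)$ is always comparable to $\beta(M)$. This is false, and in fact the upper bound is attained as well.

**Theorem 1.4.** *There are closed hyperbolic 3-manifolds $M_m$, with volumes $V_m\to\infty$, such that $\beta(M_m)\le CV_m$, while every rational surgery diagram $D$ of $M_m$ has $t(D)\ge C^{-1}V_m\log V_m$.*

Thus neither side of Theorem 1.3 can be improved by more than a constant factor. The proof also has the following topological consequence, which applies in particular to finite covers.

**Corollary 1.5.** *If there is a map $M'\to M$ of non-zero degree between closed hyperbolic 3-manifolds, then $\mathrm{cr}(M)\le C\,\mathrm{cr}(M')\log(2+\mathrm{Vol}(M))$.*

In Section 5, the thick part of $M$ is modelled by a graph of bounded valence. Our results leave the following open.

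**Question.** Is $\mathrm{cr}(M)$ comparable to the volume of $M$ plus the crossing number of this graph?

The proofs have four ingredients.

1. An inequality for weighted planar graphs (Section 2). This adapts the separator method of Alon, Seymour and Thomas [1], in the form used by Fomin and Thilikos [6]. It relies on a weighted version of Ivanov's filling inequality for discs [11], which was discretised by Cossarini [2].

2. Straightening of simplices (Section 3). This replaces the Heegaard splittings and minimal surfaces of [14], and it allows many domains to be treated at once. Straightening has been combined with Cheeger constants by Gromov [9] and by Gromov and Guth [10]. The graph-theoretic model for Theorem 1.2 is Leighton's bound on crossing number in terms of bisection width [15].

3. A construction of surgery diagrams (Sections 4 and 5). We use the map to the plane from [3], but choose it with care. The recursion that does this follows the graph-drawing method of Even, Guha and Schieber [5] (see also [17]), and uses a theorem of Dvořák and Norin [4].

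4. Manifolds modelled on Laakso's spaces [13] (Section 6). To these we apply, at every scale, a homological form of van Kampen's obstruction (compare [8]).

## 2. Weighted planar graphs

Let $T$ be a connected 4-valent graph in $S^2$ with vertex set $V$. Loops and multiple edges are allowed. Suppose that each edge $e$ has a weight $w(e)\in(0,\omega]$. For $A\subset V$, let $\ell(A)$ be the total weight of the edges from $A$ to $V-A$. Let $s(A)$ be the sum of $w(e)^2$ over all half-edges at vertices of $A$, and put $s=s(V)$.

We call $A$ a *disc* if $A$ and $V-A$ are both non-empty and span connected subgraphs. The squares dual to the vertices of $A$ then form a closed topological disc. Give each dual edge the length $w(e)$, so that the boundary of this disc has length $\ell(A)$.

A disc is *taut* if the distance between any two boundary points, measured in its 1-skeleton, equals their distance along the boundary. If $A$ is not taut, then some edge path across its interior is shorter than both boundary arcs with the same ends. This path divides $A$ into two discs, each with a smaller value of $\ell$.

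**Lemma 2.1.** *A taut disc $A$ satisfies $\ell(A)(\ell(A)-2\omega)\le 2s(A)$.*

*Proof.* Write $\ell=\ell(A)$. We may assume that $\ell>2\omega$. For Lipschitz functions $u,v$ on the boundary circle, put $\langle u,v\rangle=\oint u\,dv$. This antisymmetric bilinear form is the signed area enclosed by the plane curve $(u,v)$. For each vertex $x$ of the dual 1-skeleton of the disc, let $d_x$ be the distance from $x$ in this 1-skeleton.

Sum $\langle d_x,d_y\rangle$ over the oriented boundary edges $xy$. By tautness, if $xy$ has length $w$, then $(d_x,d_y)$ runs anticlockwise around a rectangle with sides $\sqrt2\,w$ and $\sqrt2(\ell/2-w)$. So the sum is $\sum w(\ell-2w)\ge\ell(\ell-2\omega)$.

By antisymmetry, we may instead sum around all the squares. A square with corners $x_1,\dots,x_4$ contributes $\langle u,v\rangle$, where
$$u=d_{x_3}-d_{x_1},\qquad v=d_{x_4}-d_{x_2}.$$
If $x_ix_{i+1}$ has length $w_i$, then $|u-v|\le w_1+w_3$ and $|u+v|\le w_2+w_4$. Hence the curve $(u,v)$ lies in a rectangle of area
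$$2(w_1+w_3)(w_2+w_4)\le 2\sum w_i^2 .$$

It remains to show that the winding numbers of this curve are at most $1$ in modulus. The function $u$ does not increase along shortest paths to $x_3$, and does not decrease along shortest paths to $x_1$. So, for any $c$, the subsets $\{u<c\}$ and $\{u>c\}$ of the 1-skeleton are connected and disjoint. By planarity, they cannot alternate around the boundary. Thus a generic vertical line meets the curve at most twice, as required. $\square$

**Proposition 2.2.** *Let $\lambda>4\omega$, and call $A\subset V$ short if $\ell(A)<\lambda$. Suppose that each short set is assigned an integer $\iota(A)$, such that*

(i) *$\iota(A\cup B)=\iota(A)+\iota(B)$ whenever $A$ and $B$ are disjoint and all three sets are short;*

(ii) *$\iota(\{v\})=0$ for every vertex $v$, but $\iota(V)\ne0$.*

*Then $\lambda\le\sqrt{3s/2}+6\omega$.*

*Proof.* By (ii), $T$ has at least two vertices. Put $\ell_0=\sqrt{3s/2}+3\omega$. Call a disc $A$ *light* if $s(A)\le 3s/4+\omega^2$. By Lemma 2.1, a light taut disc has $(\ell(A)-\omega)^2\le 3s/2+3\omega^2$, and so $\ell(A)\le\ell_0$.

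There is a disc $B$ such that $B$ and $V-B$ are both light. To find one, choose a spanning tree, and a vertex at which every branch has $s$-weight at most $s/2$. There are at most four branches, so the heaviest has weight at least $(s-4\omega^2)/4$. This branch will do.

Among all such discs choose one minimising $\ell(B)$. Replacing it by its complement if necessary, assume that $s(B)\ge s/2$. If $B$ were not taut, the heavier of its two pieces would contradict minimality. Hence $\ell(B)\le\ell_0$.

Suppose that $\lambda>\ell_0+3\omega$. Then $B$ and $V-B$ are short, and $\iota$ is non-zero on one of them. Inside that one, take a minimal short disc $A$ with $\iota(A)\ne0$. It is light, and it is taut by (i). So $\ell(A)\le\ell_0$.

Choose $v\in A$ adjacent to $V-A$. The components of $A-\{v\}$ are discs, and any union of them has $\ell\le\ell_0+3\omega<\lambda$. By minimality, $\iota$ vanishes on each component. Now (i) and (ii) give $\iota(A)=0$, a contradiction. $\square$

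## 3. Straightening a surgery diagram

A *straight simplex* in $M$ is the projection of a geodesic simplex in $\mathbb H^3$. It may be degenerate or have ideal vertices. Areas, volumes and intersections are counted with multiplicity. A straight triangle has area at most $\pi$, and a straight tetrahedron has volume less than $2$.

**Proposition 3.1.** *Let $D$ be a rational surgery diagram of a hyperbolic 3-manifold $M$. Then there are a connected 4-valent graph $T$ in $S^2$ with at most $t(D)$ vertices, a sum $\tau_v$ of at most $20$ oriented straight tetrahedra for each vertex $v$, and a sum $\sigma_e$ of two oriented straight triangles for each edge $e$, with the following properties. Here $f_v\colon M\to\mathbb Z$ is the signed multiplicity with which $\tau_v$ covers a point.*

(a) *$\sum_v f_v=1$ almost everywhere.*

(b) *$\partial\tau_v=\sum\pm\sigma_e$, summed over the half-edges at $v$, with opposite signs at the two ends of each edge. These triangles are faces of tetrahedra of $\tau_v$.*

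(c) *Each $f_v$ is joined to $0$ by an $L^1$-continuous path of integer-valued functions, all of total variation at most $40\pi$.*

*Proof.* A disconnected diagram describes a connected sum. Since $M$ is irreducible, we may discard all but one piece of $D$, and so assume that it is connected.

Enclose the crossings of each twist region in a disc that meets the diagram in a 2-string braid. Shrinking these discs to points gives $T$. Within each disc, encircle the two strings by a new component, and remove all full twists by changing the surgery coefficients. Each disc now contains four or five crossings, and these are incident to at most $12$ edges of the new diagram. Moreover, every component has both an over-crossing and an under-crossing.

We use Weeks' triangulation [18] of the complement of this link. It has an ideal vertex for each component, two finite vertices above and below the projection sphere, and four tetrahedra for each crossing. Transverse to each edge of the diagram is a wall made of two triangles. The four tetrahedra at a crossing are together bounded by the four adjacent walls.

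The link group maps to $\pi_1(M)$, and so acts on $\mathbb H^3$. The image of each vertex stabiliser is trivial, cyclic loxodromic or parabolic. We may therefore map the vertices of the lifted triangulation equivariantly to $\mathbb H^3\cup\partial\mathbb H^3$, using a point of $\mathbb H^3$ in the trivial case and a fixed point at infinity otherwise. Straighten all the simplices. Let $\tau_v$ consist of the tetrahedra belonging to the disc of $v$, and let $\sigma_e$ be the wall transverse to $e$. Then (b) holds.

Property (a) is a standard degree computation (compare [7]). The signed indicator functions of straight tetrahedra satisfy the cocycle identity. So $\sum f_v$ is unchanged if we subdivide barycentrically and send the new vertices equivariantly into $\mathbb H^3$. Each tetrahedron then has at most one ideal vertex, and straightening defines a map from the link complement to $M$.

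This map sends each unfilled end properly into its own cusp. A torus far out in a filled end is sent arbitrarily close to a point or a closed geodesic, or arbitrarily far into a cusp. By convexity in $\mathbb H^3$, we can extend over the filling solid torus within the same small set. The resulting proper map $M\to M$ is properly homotopic to the identity along geodesics, so it has degree one. Letting the tori go to infinity proves (a).

For (c), add the crossings in the disc one at a time. At each step, let the four new tetrahedra grow from nothing through convex subsets. The completed crossings are bounded by at most $12$ walls, of total area at most $24\pi$. A convex subset of a tetrahedron has boundary area at most $4\pi$. So the variation is at most $24\pi+16\pi$. $\square$

We will use the usual functional description of the Cheeger constant, which follows from the coarea formula. Namely, $h(U)$ is the best constant in the inequality
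$$h(U)\min_{c\in\mathbb R}\int_U|f-c|\le\int_U|\nabla f| \tag{1}$$
for functions $f$ of bounded variation on $U$. The minimum is attained at any median of $f$. In particular, if $f$ is integer-valued and its variation in $U$ is less than $\theta H(U)$, then $f$ is constant on $U$ outside a set of volume less than $\theta\,\mathrm{Vol}(U)$.

*Proof of Theorem 1.2.* Let $w_i(e)$ be the area of the part of $\sigma_e$ lying in $U_i$, and let $s_i$ be the sum of $w_i(e)^2$ over all half-edges of $T$. Since the domains are disjoint, $\sum_i w_i(e)\le2\pi$. Therefore
$$\sum_i s_i\le16\pi^2t(D).$$

Fix $i$ with $H(U_i)>80\pi$. Use the weights $w_i$, with $\omega=2\pi$ and $\lambda=H(U_i)/3$. By (b), the function $f_A=\sum_{v\in A}f_v$ has variation at most $\ell(A)$ in $U_i$. So, when $A$ is short, $f_A$ takes a single integer value $\iota(A)$ on more than two thirds of $U_i$. Any three such subsets of $U_i$ meet in positive volume, and hence $\iota$ is additive. By (a), $\iota(V)=1$.

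Each function on the path given by (c) has variation less than $H(U_i)/2$. It therefore takes a single integer value on more than half of $U_i$. This value is locally constant along the path, and so $\iota(\{v\})=0$.

Proposition 2.2 now gives $H(U_i)/3\le\sqrt{3s_i/2}+12\pi$. (If some weights vanish, raise them slightly and take a limit.) Thus $(H(U_i)-80\pi)^2\le 27s_i/2$. Summing over $i$ proves the theorem. $\square$

To bound $\beta(M)$, we must also deal with small domains.

**Lemma 3.2.** *For every $u_0$ there is a constant $C(u_0)$ such that $H(U)^2\le C(u_0)\mathrm{Vol}(U)$ for every domain $U$ of volume at most $u_0$.*

*Proof.* Let $u=\mathrm{Vol}(U)$, and let $B\subset\mathbb H^3$ be a ball of volume $u/2$. For $x\in M$, let $g_x$ be the multiplicity function of the projection of a copy of $B$ centred at a lift of $x$. Then $0$ is a median of $g_x$ on $U$. Apply (1) to $g_x$ and integrate over $x$. This gives $h(U)\,u\,\mathrm{Vol}(B)\le u\,\mathrm{Area}(\partial B)$. Hence $H(U)\le2\,\mathrm{Area}(\partial B)$, which is $O(u^{2/3})$ for $u\le u_0$. $\square$

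*Proof of the lower bound in Theorem 1.3.* By Theorem 1.2, the domains with $H(U_i)>160\pi$ contribute at most $864\pi^2t(D)$ to $\sum H(U_i)^2$. Each remaining domain has $H(U_i)^2\le C\,\mathrm{Vol}(U_i)$. This is trivial if its volume exceeds $1$, and follows from Lemma 3.2 otherwise. Finally, $\mathrm{Vol}(M)\le40\,t(D)$ by (a). $\square$

Suppose instead that $D$ is a diagram of the manifold $M'$ in Corollary 1.5. We can straighten in $M$, using the induced homomorphism $\pi_1(M')\to\pi_1(M)$. The only change is that the constant $1$ in (a) becomes the degree. The arguments above require only that this be non-zero, and so $\beta(M)\le C\,\mathrm{cr}(M')$. Thus the corollary will follow from the upper bound in Theorem 1.3.

## 4. Surgery diagrams from ordered triangulations

Given a total ordering of the vertices of a graph, two edges *interlace* if their ends can be labelled $a,b$ and $a',b'$ so that $a<a'<b<b'$. The next result refines the construction of Costantino and Thurston [3].

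**Proposition 4.1.** *Let $Z$ be a closed connected oriented 3-manifold with a simplicial triangulation having $n$ vertices, each of valence at most $\Delta$. Let $K$ be a link in the 1-skeleton. Suppose that some ordering of the vertices has $x$ pairs of interlacing edges. Then the exterior of $K$ has a rational surgery diagram with at most $C(\Delta)(n+x)$ crossings.*

*Proof.* In this proof, all bounds and all finite lists depend only on $\Delta$. We are free to drill out further curves, since they can be restored by Dehn filling.

Place the vertices in order around a circle, so that no three chords meet at an interior point. Extend linearly over the simplices to obtain $F\colon Z\to\mathbb R^2$. The images of the edges cross $x$ times. We refer to these crossings and the images of the vertices as *nodes*.

Consider a component of a fibre of $F$ that misses the 1-skeleton. It is a circle, passing through a cyclic sequence of triangles $t_1,\dots,t_r$. There is a fibre component through the same sequence over each point of the open convex polygon
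$$\Pi=\bigcap_j\operatorname{int}F(t_j).$$
Over $\partial\Pi$, the limiting loops meet the 1-skeleton. So the fibre components that miss the 1-skeleton form disjoint open solid tori $\Pi\times S^1$.

Put a small square around each node, with its corners off the chords. Put a much thinner band along each remaining segment of a chord. Among the components of the inverse image of a square, call those meeting the 1-skeleton *blocks*. Define *bars* over the bands in the same way. There is one bar over each band, one block over each vertex, and one or two blocks over each crossing. The blocks and bars are thus the vertices and edges of a connected graph $G$ of bounded valence. This graph has at most $n+2x$ vertices, and it is drawn in the plane with at most $x$ crossings.

Let $Y$ be the union of the blocks and bars. It contains $K$ in its interior. Its intersection with $\Pi\times S^1$ is the part lying over those squares and bands that meet $\partial\Pi$, and these form a collar of $\partial\Pi$ in $\Pi$. Hence $Y$ is the exterior of a link in $Z$.

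Dehn fill $Y$ along the circle fibres in its boundary, to obtain a closed manifold $\hat Y$. Let $\hat K$ be the union of $K$ and the new core curves. It suffices to find a diagram for the exterior of $\hat K$ in $\hat Y$. Meridian discs divide the filling solid tori into 2-handles, each attached to one block or bar, and we enlarge the blocks and bars by these handles.

We claim that $(\hat Y,\hat K)$ is assembled, in the pattern of $G$, from a finite list of compact connected 3-manifolds containing tangles, using a finite list of gluing maps between boundary components.

Before enlargement, a bar is a product $S\times I$. Here $S$ is a surface that is a regular neighbourhood of a fibre component $\gamma$, and $\gamma$ is a bouquet of boundedly many circles (possibly none), based at a point of the 1-skeleton. The product structure preserves $\gamma$ and its basepoint.

Now consider a block. Only boundedly many tetrahedra have an edge passing over its node. Every other tetrahedron that meets the block does so in a product (square)$\,\times I$, running between two of its faces. Replace each maximal chain of such products by a single one. After a bounded subdivision, this gives the block a polyhedral structure of bounded size, in which its intersection with $K$, the adjacent surfaces $S$ and their spines $\gamma$ are subcomplexes. So, together with these data, the blocks have finitely many homeomorphism types.

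Between two given surfaces $S$, there are finitely many isotopy classes of homeomorphisms preserving the spines and basepoints. This remains so after the boundary circles are capped off by discs with marked centres. The claim follows.

We next reduce to the case where the gluing surfaces are spheres. For each type of gluing, choose handlebodies bounded by the two surfaces, so that the gluing map joins them to form $S^3$. The relative Lickorish–Wallace theorem (see [16]) states that two compact connected oriented 3-manifolds with identified oriented boundaries are related by surgery on a link in the interior. Use it to convert each enlarged block into the connected sum of the handlebodies chosen for its boundary components. Make one choice of surgery link, disjoint from the tangle, for each of the finitely many cases. Add the cores of the surgery solid tori to $\hat K$.

The resulting manifold is made of a punctured 3-sphere for each vertex of $G$ and a copy of $S^2\times I$ for each edge. The tangles in these pieces, and the gluing maps, still come from finite lists. Each piece is the double of a ball along the complement of some discs in its boundary. One half can be taken to be a thin neighbourhood of a tree that misses the tangle, with these neighbourhoods matching up across the spheres. So the link lies in a handlebody $W$, made of balls joined in the pattern of $G$, and the ambient manifold is the double of $W$.

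Embed $W$ in $S^3$ by following the drawing of $G$. Each ball carries a tangle diagram from a finite list, and each 1-handle carries a braid from a finite list. Each crossing of the drawing contributes boundedly many crossings. Finally, choose a maximal tree of $G$, and encircle the 1-handle of every other edge by a $0$-framed unknot. Surgery on these unknots converts $S^3$ into the double of $W$. The diagram has at most $C(\Delta)(n+x)$ crossings. $\square$

## 5. The converse inequality

We first construct a triangulation to which Proposition 4.1 applies.

**Lemma 5.1.** *For every hyperbolic 3-manifold $M$, there is a closed oriented triangulated 3-manifold $Z$, with a link $K$ in its 1-skeleton $\Gamma$, such that $M$ is a Dehn filling of the exterior of $K$. The graph $\Gamma$ has valence at most $C$, and at most $C\,\mathrm{Vol}(M)$ vertices. These vertices can be mapped to points of $M$ with injectivity radius at least $1/C$, so that adjacent vertices are at distance at most $C$, and each unit ball receives at most $C$ vertices.*

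*Proof.* We use the Jørgensen–Thurston triangulation, as established by Kobayashi and Rieck [12]. Fix a Margulis constant, and let $M_0$ be the closed neighbourhood of the thick part of some fixed positive radius. The injectivity radius on $M_0$ is bounded below, and $M$ is a Dehn filling of $M_0$. For a suitable universal $\epsilon>0$, they triangulate $M_0$ by dividing its intersection with each Voronoi cell of a maximal $\epsilon$-separated subset into boundedly many tetrahedra. After two barycentric subdivisions, this triangulation is simplicial and satisfies all the stated bounds. It remains to close it up.

Each boundary torus of $M_0$ is flat, and lifts to a horosphere or to a cylinder about a geodesic. On these surfaces, points at distance $d$ in $\mathbb H^3$ are at intrinsic distance at most $\pi\sinh(d/2)$. So the triangles of the torus have bounded intrinsic diameter. Since the torus lies in the thin part, its shortest closed geodesic has bounded length. The parallel geodesics fibre it over a circle.

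If this circle is shorter than a suitable universal constant, then the torus has boundedly many triangles. We attach a triangulated solid torus with simplicial core, taken from a finite list.

Otherwise, choose at least three equally spaced fibres, whose spacing is bounded but much larger than the diameter of any triangle. The triangles meeting each chosen fibre contain a simple closed edge path parallel to it. These paths cut the torus into annuli, each with boundedly many triangles. Cone off each path to a disc, and then cone off each resulting sphere to a ball. This attaches a solid torus whose core runs through the cone points.

Let $K$ be the union of the cores. Map each new vertex to a vertex of the torus, path or annulus from which it arose. $\square$

For a connected graph $S$ with $|S|\ge2$ vertices, let $h(S)$ be the minimum of $|\partial A|/|A|$ over vertex sets with $0<|A|\le|S|/2$, where $\partial A$ is the set of edges of $S$ leaving $A$. For any finite graph $\Gamma$, put
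$$b(\Gamma)=\max\sum_i\big(h(S_i)\,|S_i|\big)^2,$$
over all collections of vertex-disjoint connected subgraphs with at least two vertices. This is superadditive over vertex-disjoint subgraphs. It is zero if $\Gamma$ has no edges, and at least $4$ otherwise.

**Lemma 5.2.** *The graph $\Gamma$ of Lemma 5.1 satisfies $|\Gamma|+b(\Gamma)\le C\beta(M)$.*

*Proof.* We first map $\Gamma$ into $M$ so that each edge consists of two geodesic segments of bounded length, and disjoint closed cells of $\Gamma$ have images at least $2\delta$ apart, for a universal $\delta>0$.

Move the vertices one at a time, by at most $1$, so that they become $\delta_1$-separated. Then choose the midpoint of each edge in turn, within a unit ball about one of its ends in $\mathbb H^3$. Only boundedly many lifts of vertices and earlier edges are nearby. If $\delta_2$ is small compared with $\delta_1$, less than half of the ball gives paths that come within $\delta_2$ of another vertex. If $\delta$ is small compared with $\delta_2$, less than half gives paths that come within $2\delta$ of an earlier disjoint edge. So a suitable midpoint exists. We also take $\delta$ smaller than the injectivity radius along the image.

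The $\delta$-balls $B_v$ about the vertices are disjoint and embedded, so $|\Gamma|\le C\beta(M)$.

For a connected subgraph $S$ with at least two vertices, let $U(S)$ be the open $\delta$-neighbourhood of its image. Vertex-disjoint subgraphs give disjoint domains, and $\mathrm{Vol}(U(S))\ge|S|/C$. So it suffices to show that $h(U(S))\ge h(S)/C$.

Let $f$ have bounded variation on $U(S)$, and let $a_v$ be its mean on $B_v$. For an edge $e$ of $S$, let $N_e\subset\mathbb H^3$ be the $\delta$-neighbourhood of a lift of $e$. This is a union of two convex sets of bounded diameter that share a $\delta$-ball. The Poincaré inequality therefore gives, for $e=vw$,
$$|a_v-a_w|+\int_{N_e}|f-a_v|\le C\int_{N_e}|\nabla f| .$$
If $c$ is a median of the numbers $a_v$, the discrete form of (1) gives
$$h(S)\sum_v|a_v-c|\le\sum_{vw}|a_v-a_w|.$$
The sets $N_e$ cover $U(S)$ with bounded multiplicity. Hence
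$$\int_{U(S)}|f-c|\le C\big(1+h(S)^{-1}\big)\int_{U(S)}|\nabla f| .$$
Since $h(S)$ is at most the maximal valence, this proves the lemma. $\square$

The last ingredient is a good ordering of the vertices. A *balanced separation* of a graph with $N$ vertices partitions them into a separator and two sets of size at most $2N/3$, with no edge between these two sets. A *tree decomposition* is a family of vertex sets, called bags, indexed by a tree. Every edge must have both ends in some bag, and the bags containing any given vertex must form a non-empty subtree.

**Theorem 5.3.** (Dvořák–Norin [4]) *If every subgraph of a graph has a balanced separation whose separator has at most $a$ vertices, then the graph has a tree decomposition with bags of size at most $15a+1$.*

**Lemma 5.4.** *Let $\Gamma$ be a graph of valence at most $\Delta$ with at least one edge, and let $b=b(\Gamma)$. Then some ordering of its vertices has at most $C\Delta^2\,b\log_2b$ pairs of interlacing edges.*

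*Proof.* Any subgraph $R$ with at least two vertices has a vertex set $A$ with $0<|A|\le|R|/2$ that is joined to the rest of $R$ by at most $\sqrt b\,|A|/|R|$ edges. This follows from the definition of $b$ if $R$ is connected, and is trivial otherwise.

Start with a subgraph on $N\ge2$ vertices, and remove such sets successively until at most $2N/3$ vertices remain. More than $N/3$ then remain. Each removed set $A$ cuts at most $\sqrt b\,|A|/(2N/3)$ edges, so at most $\sqrt b$ edges have been cut in total. Taking one end of each cut edge gives a balanced separation. By Theorem 5.3, $\Gamma$ has a tree decomposition with bags of size at most $16\sqrt b$.

There is a bag $Q$ such that every component $\Gamma_j$ of $\Gamma-Q$ has $b(\Gamma_j)\le b/2$. For otherwise, let each node of the tree point towards the branch containing a component that violates this. Two adjacent nodes then point at each other. Their components are disjoint, contradicting superadditivity.

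List $Q$ first, and then the graphs $\Gamma_j$ one after another, each ordered recursively. Graphs with no edges are ordered arbitrarily. The number of edges passing over any point of this ordering is at most
$$16\Delta\sqrt b\,\sum_{i\ge0}2^{-i/2}\le55\Delta\sqrt b .$$
Edges in different graphs $\Gamma_j$ do not interlace. At most $16\Delta\sqrt b$ edges meet $Q$, and an edge interlacing one of these passes over one of its two ends. So there are at most $C\Delta^2b$ interlacing pairs besides those within a single $\Gamma_j$. Since $\sum_j b(\Gamma_j)\le b$ and $b(\Gamma_j)\le b/2$, the lemma follows by induction. $\square$

*Proof of the upper bound in Theorem 1.3.* Take $Z$, $K$ and $\Gamma$ from Lemma 5.1. By Lemma 5.4 and Proposition 4.1,
$$\mathrm{cr}(M)\le C\big(|\Gamma|+b(\Gamma)\log b(\Gamma)\big).$$
We have $b(\Gamma)\le C|\Gamma|^2\le C\,\mathrm{Vol}(M)^2$, which bounds the logarithm. Lemma 5.2 completes the proof. $\square$

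## 6. The necessity of the logarithm

In this section we prove Theorem 1.4. Fix $m\ge2$. For $x\in\mathbb Z/3^m\mathbb Z$, let $\nu(x)$ be the largest $i\le m-1$ such that $3^i$ divides $x$. Start with the union of circles
$$(\mathbb R/3^m\mathbb Z)\times\{0,1,2\}^m,$$
and write the second co-ordinate as a word $a=(a_0,\dots,a_{m-1})$. At each integer $x$, identify $(x,a)$ with $(x,a')$ whenever $a$ and $a'$ differ only in digit $\nu(x)$. The result is a connected 6-valent graph $\Lambda_m$ with $9^m$ edges. By Petersen's 2-factor theorem, it covers the bouquet of three circles.

Fix a closed hyperbolic 3-manifold $N$ containing three disjoint connected two-sided surfaces whose union does not separate. For example, double a compact orientable hyperbolic 3-manifold with four totally geodesic boundary components. Collapsing each product neighbourhood of these surfaces to an interval, and their complement to a point, maps $N$ to the bouquet with connected fibres. Let $M_m\to N$ be the pull-back of the covering $\Lambda_m$. Its volume $V_m$ is a fixed multiple of $9^m$, and the maps $M_m\to\Lambda_m$ are uniformly Lipschitz.

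**Lemma 6.1.** $\beta(M_m)\le CV_m$.

*Proof.* It suffices to show that $H(U)^2\le Cu$ for every domain $U$ of volume $u$. By Lemma 3.2, we may assume that $u$ is large.

For $0\le j\le m-1$, consider the composition
$$M_m\to\Lambda_m\to\mathbb R/3^j\mathbb Z .$$
By the coarea formula, the fibre over some non-integer point meets $U$ in area at most $Cu/3^j$. Each component of the complement of this fibre lies over an interval of length $3^j$ in $\mathbb R/3^m\mathbb Z$. This interval contains only one multiple of $3^j$, so at most $j+1$ digits vary within the component. Its volume is therefore at most $C_19^j$, for a fixed $C_1$.

Choose the largest $j\le m-1$ with $C_19^j\le u/3$. Since $u\le C9^m$, we have $9^j\ge u/C$. Some union of components contains between one third and two thirds of $U$. Hence $H(U)\le Cu/3^j\le C\sqrt u$. $\square$

Now let $D$ be any rational surgery diagram of $M_m$, and take $T$, $\tau_v$, $\sigma_e$ and $f_v$ from Proposition 3.1. Call a piecewise geodesic map from a graph to $M_m$ *generic* if it meets the faces of the tetrahedra finitely often and transversely, away from their edges and from its own vertices, and if the sum in (a) is finite and equal to $1$ at the image of each vertex.

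**Lemma 6.2.** *For any generic map $K_{3,3}\to M_m$, there is a vertex $v$ of $T$ and a pair of disjoint edges of $K_{3,3}$ whose images both meet tetrahedra of $\tau_v$.*

*Proof.* We work modulo $2$. To each vertex $y$ and edge $P$ of $K_{3,3}$, associate the chains
$$z_y=\sum_v f_v(y)\,v,\qquad c_P=\sum_e|P\cap\sigma_e|\,e$$
in $T\subset S^2$. By (a), each $z_y$ consists of an odd number of points. By (b), $\partial c_P=z_y+z_{y'}$ when $P$ joins $y$ to $y'$.

Suppose that the lemma fails. Then disjoint closed cells of $K_{3,3}$ give disjoint chains, since any two such cells lie in disjoint edges. So the sum
$$I=\sum c_P\cdot c_{P'}$$
of intersection numbers, over unordered pairs of disjoint edges, is zero.

The chains of the four edges disjoint from $P$ sum to a cycle. Hence $I$ is unchanged if $c_P$ is replaced by any chain in $S^2$, in general position, with the same boundary. For each edge $P=yy'$ in turn, replace $c_P$ by a sum of arcs, one from each point of $z_y$ to each point of $z_{y'}$.

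Every choice of one point from each of the six sets $z_y$ now determines a drawing of $K_{3,3}$. Each pair of arcs counted by $I$ occurs in an odd number of these drawings, so $I$ is the sum of the corresponding counts for the drawings. By van Kampen's theorem, disjoint edges cross an odd number of times in total in any drawing of $K_{3,3}$. The number of drawings is odd. So $I=1$, a contradiction. $\square$

*Proof of Theorem 1.4.* Choose three geodesic loops at a basepoint of $N$ that map to the generators of the fundamental group of the bouquet. These lift to a map $\Lambda_m\to M_m$. Move each vertex independently to a uniformly random point of a small ball of fixed radius about it, keeping the edges geodesic. The map is almost surely generic.

For an edge $\varepsilon$ of $\Lambda_m$, let $p_v(\varepsilon)$ be the probability that it meets a tetrahedron of $\tau_v$. We claim that
$$\sum_\varepsilon p_v(\varepsilon)\le C. \tag{2}$$
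Work in $\mathbb H^3$. A segment that meets a tetrahedron either starts inside it or meets a face. The first event has probability at most $C$ times the volume of the tetrahedron within a fixed distance of the unperturbed segment. By Crofton's formula, the second has probability at most $C$ times the area of the faces within this distance. These neighbourhoods of the lifted edges have bounded overlap. The total volume and face area of $\tau_v$ are bounded, and so (2) follows.

A *site of level $j$*, where $0\le j\le m-2$, consists of digits $a_{j+2},\dots,a_{m-1}$ and an element $x\in\mathbb Z/3^m\mathbb Z$ divisible by $3^{j+1}$ but not by $3^{j+2}$. There are $2\cdot9^{m-j-2}$ such sites. The edges over $[x,x+3^j]$ with the given high digits fall into nine sets $E_{rs}$, according to the values $r=a_j$ and $s=a_{j+1}$.

Say that an unordered pair of edges *belongs* to the site if one lies in $E_{rs}$ and the other in $E_{r's'}$, with $r\ne r'$ and $s\ne s'$. Two such edges have no common vertex, so their random positions are independent. A pair belongs to at most one site, because $j+1$ is the highest digit in which its edges differ, and the remaining data are then determined.

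At each site we construct a random map of $K_{3,3}$ into $\Lambda_m$. Independently of the perturbation, choose six independent uniform words
$$\alpha^0,\alpha^1,\alpha^2,\ \gamma^0,\gamma^1,\gamma^2\in\{0,1,2\}^j .$$
Let $P_{rs}$ be the path in $E_{rs}$ from $x$ to $x+3^j$ whose low digits start as $\alpha^r$ and finish as $\gamma^s$, with digit $i$ being changed at $x+3^i$. This is a path because $\nu(x+3^i)=i$. Its first vertex depends only on $r$, because $\nu(x)=j+1$. Its last vertex depends only on $s$, because $\nu(x+3^j)=j$. So the nine paths define a map of $K_{3,3}$.

Each edge of $E_{rs}$ lies in $P_{rs}$ with probability $3^{-j}$, and the paths of disjoint edges of $K_{3,3}$ are independent. Lemma 6.2 and the union bound therefore give
$$1\le 9^{-j}\sum_v\sum_{\{\varepsilon,\varepsilon'\}}p_v(\varepsilon)\,p_v(\varepsilon'),$$
where the inner sum is over the pairs belonging to the site. Multiply by $9^j$, and sum over all sites of all levels. Using (2), we obtain
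$$2(m-1)9^{m-2}\le\sum_v\Big(\sum_\varepsilon p_v(\varepsilon)\Big)^2\le C\,t(D).$$
Since $V_m$ is a fixed multiple of $9^m$, this gives $t(D)\ge C^{-1}V_m\log V_m$. Together with Lemma 6.1, it proves the theorem. $\square$
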